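\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EN}{E_0^{\mathbb{N}}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}

\title{The $\EN$ dichotomy for countable structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Borel equivalence relation which is classifiable by
countable structures either is essentially countable or admits a
continuous embedding of $\EN$. This solves a problem of Hjorth and
Kechris \cite{HK97,HK01}, who obtained the dichotomy for actions of
closed subgroups of $S_\infty$ having an invariant metric. The proof
combines a combinatorial forcing on the finite tuples of a rigid
structure with a fusion along the binary tree. We deduce that for these
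relations essential countability can be tested on compact sets, and that
a closed subgroup of $S_\infty$ is locally compact exactly when $\EN$
embeds into none of its orbit equivalence relations.
\end{abstract}

\maketitle

\section{Introduction.}

In \cite{HKL90}, Harrington, Kechris and Louveau show that the relation
$E_0$ of eventual equality of binary sequences is the least Borel
equivalence relation which is not smooth. The next natural class after
the smooth relations consists of the \textit{essentially countable}
ones, that is, those Borel reducible to a Borel equivalence relation with
countable classes. A basic example outside this class is $\EN$, the
product of countably many copies of $E_0$.

Hjorth and Kechris \cite{HK97,HK01} proved that $\EN$ is the only
obstruction to essential countability for Borel orbit equivalence
relations of closed subgroups of $S_\infty$ \textit{admitting a two-sided
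invariant metric}, and for the relations reducible to them. This is their
Seventh Dichotomy Theorem. They raised the problem of removing the
assumption on the metric. Equivalently, the problem asks for the same
dichotomy for all Borel relations which are \textit{classifiable by
countable structures}, meaning Borel reducible to isomorphism of countable
structures. Later work on groups with an invariant metric is found in
\cite{Mil} and \cite{Gre}. For arbitrary Polish groups, Hjorth \cite{Hj}
characterized essential countability by a family of obstructions, the
stormy actions. More recently Shani \cite{Sh} showed that $\EN$ reduces to
an analytic equivalence relation as soon as it has a Borel homomorphism
to it which does not generically factor through finitely many coordinates.
To our knowledge the problem itself has remained open. We solve it in
Theorem \ref{main}.

Our scheme of proof resembles the one by which Mijares \cite{Mij} parametrizes
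the abstract Ellentuck theorem with perfect sets, although the theorems of
\cite{Mij} are not invoked. The scheme has two parts. One is a
combinatorial forcing in the tradition of Nash-Williams \cite{Nas} and
Galvin--Prikry \cite{GP}, in which either acceptance takes over or
rejection can be carried from each finite approximation to the next. The
other is a fusion which attends to all the nodes of a level of the binary
tree before passing to the next level. Here the approximations are finite
tuples of a structure, and a tuple accepts the elements of those sets
definable from it which are superfluous for generating the structure.
Both sides of the resulting alternative allow us to divide the structure
into layers. The layers then do the work of the normal open subgroups
which an invariant metric would have supplied.

Several ideas are borrowed. Hereditarily countable sets are used as
invariants in \cite{FS}, \cite{HKL98} and \cite{Fr}. Invariant forms of the
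Gandy--Harrington topology, and the construction of embeddings from
products of group elements, go back to \cite{HKL90}, \cite{HK01} and
\cite{Hj}. Our negligible sets imitate the non-generators of Frattini,
and the duplication argument in Lemma \ref{caseB} is modelled on the
calculus of Keisler's quantifier ``there are uncountably many''
\cite{Kei}.

Section 2 collects the background. The dichotomy is proved in section 3,
and sections 4 and 5 contain applications.

\section{Countable Structures. Summary of the facts needed.}

Our general references are \cite{Kec} and \cite{Gao}. We write $2^\infty$
for the Cantor space. Fix $c:\N\to\N$ taking each value infinitely often,
and call $c^{-1}(n)$ the $n$th \textit{column}. We regard $\EN$ as the
relation on $2^\infty$ which holds between $u$ and $v$ when they differ at
only finitely many places of each column. By $E\sqsubseteq_c F$ we mean
that there is a continuous injective reduction of $E$ to $F$. It is well
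known that $\EN$ is not essentially countable, and that neither is its
restriction to any nonmeager Borel set (see \cite{HK01,Sh}).

Let $L$ be a countable relational language and $\Mod_L$ the space of
$L$-structures with universe $\N$. A structure is \textit{rigid} if its
only automorphism is the identity. The following consequence of Scott's
analysis is known (cf.\ \cite{FS,Fr,HKL98}).

\begin{lem}\label{rigid}
Let $E$ be a Borel equivalence relation on a Polish space $X$,
classifiable by countable structures. There is a Borel map $z\mapsto A_z$
from $X$ into some $\Mod_L$ such that every $A_z$ is rigid, and
$z\,E\,z'$ iff $A_z\cong A_{z'}$.
\end{lem}

\begin{proof}
Let $z\mapsto B_z$ be a Borel reduction to isomorphism. For a tuple
$\bar a$ of $B_z$, let $\chi^z_0(\bar a)\subseteq\N$ code its atomic type,
and for $\beta>0$ put
$$\chi^z_\beta(\bar a)=\{(\xi,\chi^z_\xi(\bar ab)):\xi<\beta,\ b\in\N\}.$$
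Equality of these sets is the usual back-and-forth equivalence of length
$\beta$. There is $\alpha<\omega_1$ such that $\chi^z_\alpha(\emptyset)$ is
a complete invariant for $E$. Indeed, consider the countable linear
orders which index a back-and-forth system between $B_z$ and $B_{z'}$ for
some $(z,z')\notin E$. They form an analytic set. If there were no such
$\alpha$, this set would contain all the well-orders, hence also an
ill-founded order, and this would give $B_z\cong B_{z'}$ for an
inequivalent pair.

Take the least transitive set containing $\chi^z_\alpha(\emptyset)$ and
all the natural numbers, with the relation $\in$ and a predicate for the
element $\chi^z_\alpha(\emptyset)$. Isomorphisms between transitive sets
are identities, so this structure is rigid and its isomorphism type is a
complete invariant. Its elements are named by a fixed countable set of
terms. By induction on rank, equality and membership between terms are
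Borel conditions on $z$. Deleting repetitions gives $A_z$.
\end{proof}

By a \textit{formula} in $k$ variables we mean an isomorphism invariant
set $\varphi\subseteq\Mod_L\times\N^k$. The notation
$M\models\varphi(\bar a)$ then makes sense for every countably infinite
$L$-structure $M$, and we put
$\varphi(\bar a,M)=\{b:M\models\varphi(\bar a,b)\}$. The $\Sigma^1_1$
formulas include the atomic formulas and their negations. They are closed
under $\wedge$, $\vee$, $\exists$, and under adding, permuting or
identifying variables.

A formula is \textit{functional} if $\varphi(\bar a,M)$ has at most one
element for all $M$ and $\bar a$. Given a family $\Phi$ of functional
formulas and $D\subseteq M$, let $\cl_\Phi(D)$ be the union of the sets
$\varphi(\bar a,M)$ with $\varphi\in\Phi$ and $\bar a$ from $D$. We say
that $M$ is \textit{finitely $\Phi$-generated} if $M=\cl_\Phi(F)$ for some
finite $F$. When $\Phi$ is the countable family of all functional
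$\Sigma^1_1$ formulas we omit it from the notation. This family contains
equality and is closed under composition, so $\cl$ is a finitary closure
operator.

Consider the following property of a set $B\subseteq\Mod_L\times\N^{k+1}$:
its saturation under isomorphism is functional. The property is $\Pi^1_1$
on $\Sigma^1_1$, so the first reflection theorem yields two facts.

\begin{itemize}
\item[(F1)] The condition ``$b\in\cl(\bar a)$ in $M$'' is $\Pi^1_1$,
because it can always be witnessed by a $\Delta^1_1$ set with this property.
\item[(F2)] Every functional $\Sigma^1_1$ formula is contained in a
functional Borel formula. To see this, alternate reflection and saturation
infinitely many times and take the union.
\end{itemize}

We also need two standard results.

\begin{itemize}
\item[(F3)] If $Z\subseteq\Mod_L$ is a nonempty $\Sigma^1_1$ set, then so
is $\{M\in Z:\omega_1^M=\omega_1^{CK}\}$. The $\Sigma^1_1$ subsets of the
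latter set form a basis of clopen sets for a Polish topology, the
Gandy--Harrington topology (see \cite{Gao}).
\item[(F4)] A separable metrizable space which is the image of a Polish
space under a continuous open map is Polish \cite[8.19]{Kec}.
\end{itemize}

All of this relativizes to any real parameter.

\section{The dichotomy.}

The purpose of this section is to prove the following.

\begin{thm}\label{main}
Let $E$ be a Borel equivalence relation on a Polish space, classifiable
by countable structures. Then exactly one of the following holds:
\begin{itemize}
\item[(a)] $E$ is essentially countable.
\item[(b)] $\EN\sqsubseteq_c E$.
\end{itemize}
\end{thm}

It will be derived from a statement about rigid structures.

\begin{thm}\label{tool}
Let $X$ be Polish and let $z\mapsto A_z$ be a Borel map from $X$ to
$\Mod_L$ with every $A_z$ rigid. Put $z\,E\,z'$ iff $A_z\cong A_{z'}$. Then
one of the following holds:
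\begin{itemize}
\item[(a)] There is a countable family $\Phi$ of functional Borel formulas
such that every $A_z$ is finitely $\Phi$-generated.
\item[(b)] $\EN\sqsubseteq_c E$.
\end{itemize}
\end{thm}

Until Theorem \ref{tool} is proved, we fix such a map and \textit{assume
that (a) fails}. After relativizing, the set of all copies of the
structures $A_z$ is $\Sigma^1_1$. Let $Z$ consist of those copies which
are not finitely generated. It is $\Sigma^1_1$ by (F1) and nonempty by
(F2). Give $Z_0=\{M\in Z:\omega_1^M=\omega_1^{CK}\}$ the
Gandy--Harrington topology.

It is convenient to give each element infinitely many names. Let $P$ be
the Polish space of maps $e:\N\to\N$ taking each value infinitely often.
For $e\in P$ and $M\in Z_0$, let $e^*M$ be the structure on $\N$ obtained
by pulling back along $e$ the relations of $M$ together with equality.
Put
$$Y=\{e^*M:e\in P,\ M\in Z_0\}.$$
For $y\in Y$, let $M(y)$ be the quotient of $y$ by the pulled back
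equality. It is rigid and not finitely generated. Natural numbers will be
called \textit{names}, and inside formulas a name stands for its class in
$M(y)$. We topologize $Y$ by the sets
$$[\varphi,\bar a]=\{y\in Y:M(y)\models\varphi(\bar a)\},$$
where $\varphi$ is a $\Sigma^1_1$ formula and $\bar a$ is a tuple of names.
We use the same notation for other formulas. Permutations of $\N$ act on
$Y$ by homeomorphisms. Any finite tuple of elements of $M(y)$ can be given
\textit{fresh} names, that is, pairwise distinct names outside any
prescribed finite set.

\begin{lem}\label{space}
The space $Y$ has these properties:
\begin{itemize}
\item[(a)] It is Polish.
\item[(b)] If $y\in Y$, $\varphi$ is $\Sigma^1_1$ and
$\varphi(\bar a,M(y))=\{b\}$, then $b\in\cl(\bar a)$.
\item[(c)] For each countable family $\Theta$ of Borel formulas there is a
dense $G_\delta$ set $Y_0\subseteq Y$, invariant under finitely supported
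permutations, in which all the sets $[\theta,\bar a]\cap Y_0$ with
$\theta\in\Theta$ are clopen. Moreover, if $y\in Y_0$, $\theta\in\Theta$
and $M(y)\models\theta(\bar a)$, then $\bar a$ satisfies a $\Sigma^1_1$
formula which implies $\theta$ in $M(y)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Consider the surjection $(e,M)\mapsto e^*M$ from $P\times Z_0$ to $Y$.
By (F3), the preimage of each basic set is clopen. If $B\subseteq Z_0$ is
$\Sigma^1_1$, the image of $\{e:e\bar a=\bar m\}\times B$ is
$[\varphi,\bar a]$, where $\varphi$ is the saturation of
$B\times\{\bar m\}$. So the map is continuous and open, and the basic sets
of $Y$ are clopen. They are countably many and separate points, so $Y$ is
separable metrizable. Now apply (F4).

(b) We may replace $M(y)$ by a copy $M\in Z_0$. Let $\chi(\bar v)$ be the
$\Sigma^1_1$ formula saying that $\varphi(\bar v,\cdot)$ has at least two
solutions. By (F3) there is a $\Sigma^1_1$ set $B$ containing $M$, no member
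of which satisfies $\chi(\bar a)$. The saturation $\psi$ of
$B\times\{\bar a\}$ is disjoint from $\chi$. Hence $\psi\wedge\varphi$ is
functional, and it witnesses $b\in\cl(\bar a)$.

(c) The first assertion follows from the Baire property. For the second,
we may assume that $\bar a$ consists of distinct names. Choose a basic set
with
$$y\in[\psi,\bar a\bar b]\cap Y_0\subseteq[\theta,\bar a],$$
where $\bar a\bar b$ has no repetitions. We claim that
$\exists\bar w\,\psi(\bar v,\bar w)$ implies $\theta(\bar v)$ in $M(y)$.
Suppose $M(y)\models\psi(\bar a',\bar b')$, the names being fresh. Take a
finitely supported $\gamma$ sending $\bar a'\bar b'$ to $\bar a\bar b$.
Then $\gamma y\in[\psi,\bar a\bar b]\cap Y_0$, so
$M(y)\models\theta(\bar a')$.
\end{proof}

\medskip

{\bf Combinatorial Forcing.} Let $M=M(y)$ with $y\in Y$. A subset of $M$
is \textit{definable over} $\bar a$ if it is $\varphi(\bar a,M)$ for a
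$\Sigma^1_1$ formula $\varphi$, and \textit{definable} if it is definable
over some tuple. A set $D$ \textit{spans} if $\cl(D\cup F)=M$ for some
finite $F$. A definable set $N$ is \textit{negligible} if for every
definable $D$,
$$N\cup D\ \mbox{spans}\quad\Longrightarrow\quad D\ \mbox{spans}.$$
A tuple $\bar a$ \textit{accepts} an element $b$ if $b$ belongs to a
negligible set definable over $\bar a$. Otherwise $\bar a$
\textit{rejects} $b$.

\begin{lem}\label{basic}
\begin{itemize}
\item[(a)] Singletons are negligible, and so are finite unions of
negligible sets. The set $M$ is not negligible.
\item[(b)] If $\bar a$ rejects $b$, then $b$ is different from the entries
of $\bar a$, and every tuple formed from these entries rejects $b$.
\end{itemize}
\end{lem}

\begin{proof}
A singleton can be absorbed into the finite set $F$. If $N_1,N_2$ are
negligible and $N_1\cup N_2\cup D$ spans, then the definable set
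$N_2\cup D$ spans, and hence so does $D$. The set $M$ spans while
$\emptyset$ does not, since $M$ is not finitely generated. This proves
(a), and (b) follows.
\end{proof}

Fix, for each number of variables, a list $\varphi_0,\varphi_1,\dots$ of
the $\Sigma^1_1$ formulas. Let $N_n(\bar c)$ be the union of those sets
among $\varphi_0(\bar c,M),\dots,\varphi_n(\bar c,M)$ which are negligible.
For a $\Sigma^1_1$ formula $\delta$, put
$$D_n(\delta,\bar c)=\cl\big(\bar c\cup\delta(\bar c,M)\cup N_n(\bar c)\big).$$
These sets increase with $n$.

\begin{lem}\label{alt}
For every $y\in Y$, the structure $M=M(y)$ satisfies at least one of the
following:
\begin{itemize}
\item[(A)] For some $\delta$ and $\bar c$, the sets $D_n(\delta,\bar c)$
are proper subsets of $M$ whose union is $M$.
\item[(B)] For every tuple $\bar a$, every non-negligible definable set
has an element rejected by $\bar a$.
\end{itemize}
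\end{lem}

\begin{proof}
Suppose that $\bar a$ accepts all the elements of a non-negligible
definable set $S$. There are a definable $D$ which does not span and a
finite $F$ with $\cl(S\cup D\cup F)=M$. Let $\bar c$ include $\bar a$, $F$
and the parameters of $D$, and write $D=\delta(\bar c,M)$. We have
$S\subseteq\bigcup_nN_n(\bar c)$, and $\cl$ is finitary, so the sets
$D_n(\delta,\bar c)$ cover $M$. Since $N_n(\bar c)$ is negligible,
$D\cup N_n(\bar c)$ does not span. Thus $D_n(\delta,\bar c)\neq M$.
\end{proof}

Let $\Theta$ consist of the following formulas and their negations, for
all $n$, all lengths of tuples and all $\Sigma^1_1$ formulas $\varphi$
and $\delta$:
\begin{itemize}
\item ``$\varphi(\bar a,M)$ is negligible'';
\item ``$\bar a$ rejects $b$'';
\item ``$b\in D_n(\delta,\bar c)$'';
\item ``$\delta$ and $\bar c$ witness (A)''.
\end{itemize}
They are obtained from $\Sigma^1_1$ formulas by countable Boolean
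operations and quantification over elements. So they define Borel subsets
of $Y$, which is all that the proof of Lemma \ref{space}(c) uses of a Borel
formula. Fix the set $Y_0$ which that proof gives for $\Theta$.

\medskip

We now describe the object which both alternatives will produce. A
\textit{layered system} consists of:
\begin{itemize}
\item the group $\Gamma$ of all finitely supported permutations of $\N$
which fix pointwise a given finite set;
\item a nonempty Polish space $W$ on which $\Gamma$ acts by homeomorphisms;
\item continuous $\Gamma$-equivariant maps assigning to each $x\in W$ a
point $y_x\in Y$, a function $\lambda_x:\N\to\N$ and a set
$K_x\subseteq\N$.
\end{itemize}
We write $M(x)$ for $M(y_x)$. We call $\lambda_x(a)$ the \textit{layer} of
the name $a$, and say that the names in $K_x$ are \textit{marked}. Put
$$\Gamma_n(x)=\{\gamma\in\Gamma:\gamma a=a\ \mbox{whenever}\ \lambda_x(a)\leq n\}.$$
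Two conditions are required for every $n$:
\begin{itemize}
\item[(S1)] The points having a marked name of layer $>n$ are dense in $W$.
\item[(S2)] Suppose that $U\subseteq W$ is nonempty and open, and that $b$
is marked and has layer $>n$ at all points of $U$. Then there are $x\in U$
and $\gamma\in\Gamma_n(x)$ such that $\gamma x\in U$, and $b$ and
$\gamma^{-1}b$ name different elements of $M(x)$.
\end{itemize}
For fixed $\gamma$, the condition $\gamma\in\Gamma_n(x)$ is clopen in $x$,
and the conclusion of (S2) is open in $x$. Hence the restriction of a
layered system to a $\Gamma$-invariant dense $G_\delta$ set is again a
layered system.

\begin{lem}\label{caseA}
If (A) holds for some point of $Y_0$, then there is a layered system.
\end{lem}

\begin{proof}
Fix $\delta$ and a tuple of names $\bar c$ which witness (A) at some point
of $Y_0$. Let $W$ be the clopen subset of $Y_0$ where they do so, and let
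$\Gamma$ fix $\bar c$. Put $y_x=x$, mark all the names, and let
$\lambda_x(a)$ be the least $n$ with $a\in D_n(\delta,\bar c)$ in $M(x)$.
These maps are continuous and equivariant. Condition (S1) holds because
the sets $D_n(\delta,\bar c)$ are proper.

For (S2), take any $x\in U$ and a basic set with
$x\in[\varphi,\bar d\bar e]\cap W\subseteq U$. We arrange that
$\bar d\bar e$ has no repetitions, that $\bar d$ includes $\bar c$ and has
layers $\leq n$, and that $\bar e$ includes $b$ and has layers $>n$. By
Lemma \ref{space}(c) we may strengthen $\varphi$ so that, in $M(x)$, all
the entries of every solution of $\varphi(\bar d,\cdot)$ lie outside
$D_n(\delta,\bar c)$.

Since $\cl(\bar d)\subseteq D_n(\delta,\bar c)$, we have
$b\notin\cl(\bar d)$. Apply Lemma \ref{space}(b) to the formula obtained
from $\varphi$ by quantifying existentially the entries of $\bar e$ other
than $b$. We get a solution $\bar e'$ of $\varphi(\bar d,\cdot)$ whose entry
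in the place of $b$ is an element different from $b$. Give $\bar e'$ fresh
names. Their layers are $>n$, so the permutation exchanging $\bar e$ with
$\bar e'$ is as required.
\end{proof}

\begin{lem}\label{caseB}
If (B) holds for every point of $Y_0$, then there is a layered system.
\end{lem}

\begin{proof}
Let $\Gamma$ be the group of all finitely supported permutations. Let $W$
consist of the quadruples $x=(y,\lambda,K,\prec)$, where $y\in Y_0$,
$\lambda:\N\to\N$, $K\subseteq\N$ and $\prec$ is a linear order on $\N$,
such that:
\begin{itemize}
\item[(i)] $a\prec b$ implies $\lambda(a)\leq\lambda(b)$;
\item[(ii)] each $b\in K$ is rejected in $M(y)$ by every finite tuple of its
$\prec$-predecessors.
\end{itemize}
By the choice of $Y_0$ these conditions are closed in the product
topology. So $W$ is Polish, and $\Gamma$ acts on it by transport of
structure.

Suppose that $y\in Y_0$ is given, together with layers, marks and an order
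on a finite set of names which satisfy (i) and (ii). These data can be
\textit{completed} to a point of $W$: place all the other names on top,
unmarked, in a single sufficiently high layer. In particular
$W\neq\emptyset$.

A basic neighborhood of $x=(y,\lambda,K,\prec)$ prescribes the order, the
layers and the marks of finitely many names $a_1\prec\dots\prec a_k$, and a
$\Sigma^1_1$ formula $\psi(a_1,\dots,a_k)$. By (B) and Lemma
\ref{basic}(a), some element of $M(y)$ is rejected by $(a_1,\dots,a_k)$.
Give it a fresh marked name, place this name after $a_k$ in a sufficiently
high layer, and complete. This proves (S1).

For (S2), take such a neighborhood inside $U$, with $b=a_j$ for some $j$.
Let $a_1,\dots,a_m$ be the names of layer $\leq n$ in the list, so that
$m<j$. Write $M=M(y)$. Going downwards from $\psi_k=\psi$, we choose
$\Sigma^1_1$ formulas $\psi_i$ true of $(a_1,\dots,a_i)$, for
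$m\leq i\leq k$, with the following property for $i>m$:
\begin{itemize}
\item[$(*)$] whenever $M\models\psi_{i-1}(\bar p)$, the set
$\psi_i(\bar p,M)$ is nonempty, and it is non-negligible if $a_i$ is marked.
\end{itemize}
If $a_i$ is unmarked, let $\psi_{i-1}$ be $\exists w\,\psi_i$. If $a_i$ is
marked, then by (ii) the set $\psi_i(a_1,\dots,a_{i-1},M)$, which contains
$a_i$, is not negligible. In this case Lemma \ref{space}(c) provides
$\psi_{i-1}$.

Next we choose elements $p_{m+1},q_{m+1},p_{m+2},q_{m+2},\dots,p_k,q_k$ of
$M$, in this order, so that for each $i$
$$M\models\psi_i(a_1,\dots,a_m,p_{m+1},\dots,p_i)\wedge
\psi_i(a_1,\dots,a_m,q_{m+1},\dots,q_i).$$
When $a_i$ is marked, we also ask that each of $p_i,q_i$ be rejected by the
tuple made of $a_1,\dots,a_m$ and \textit{all} the elements chosen before
it. This is possible by $(*)$ and (B). Since $a_j$ is marked,
$q_j\neq p_j$ by Lemma \ref{basic}(b).

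Give the chosen elements fresh names. Then move $y$ by a finitely
supported permutation fixing $a_1,\dots,a_m$, so that the name of $p_i$
becomes $a_i$. Let $a_i'$ be the resulting name of $q_i$. Order the names by
$$a_1\prec\dots\prec a_m\prec a_{m+1}\prec a'_{m+1}\prec\dots\prec a_k\prec a'_k.$$
Keep the layer and the mark prescribed for each $a_i$, and give the same
ones to $a_i'$. Conditions (i) and (ii) hold, so we may complete to a point
$x'\in W$. Let $\gamma$ exchange $a_i$ with $a_i'$ for $m<i\leq k$. Then
$\gamma\in\Gamma_n(x')$, both $x'$ and $\gamma x'$ lie in $U$, and $b$ and
$\gamma^{-1}b$ name the different elements $p_j$ and $q_j$.
\end{proof}

Given a layered system, write $x\sim x'$ if $M(x)\cong M(x')$, and put
$$R_n=\{(x,\gamma x):x\in W,\ \gamma\in\Gamma_n(x)\}.$$
We have $\Gamma_n(gx)=g\Gamma_n(x)g^{-1}$ for all $g\in\Gamma$. It follows
that the $R_n$ are equivalence relations, invariant under the diagonal
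action of $\Gamma$. They decrease with $n$ and are contained in $\sim$.
Let $F_n$ be the closure of $R_n$ in $W\times W$.

\begin{lem}\label{two}
In every layered system:
\begin{itemize}
\item[(a)] If $x_n\,R_n\,x_{n+1}$ for all $n$ and $x_n\to x$, then
$x_0\sim x$.
\item[(b)] For every $n$, the relation $\sim$ is meager in $F_n$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Write $x_n=g_nx_0$, with $g_{n+1}g_n^{-1}\in\Gamma_n(x_n)$. The name
$g_na$ has layer $\lambda_{x_0}(a)$ in $x_n$, so $g_na$ is constant for
$n\geq\lambda_{x_0}(a)$. Also $\lambda_{x_n}(a)=\lambda_x(a)\leq n$ for all
large $n$, so $g_n^{-1}a$ is eventually constant. Thus $g_n$ converges to a
permutation $g$ of $\N$. Looking at atomic formulas we get $y_x=gy_{x_0}$.

(b) We begin with a remark. If an open rectangle $U\times V$ meets $F_n$,
then there is a nonempty open $V'\subseteq V$ every point of which is
$R_n$-related to a point of $U$. Indeed, the rectangle contains a pair
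$(\gamma x,x)$ with $\gamma\in\Gamma_n(x)$, and the same $\gamma$ works
near $x$.

The relation $\sim$ is analytic. If it is not meager in $F_n$, it is
comeager in a nonempty set $F_n\cap(U\times V)$ with $U,V$ open. By the
remark and (S1), we may shrink $V$ so that some name $b$ is marked and has
layer $>n$ throughout $V$.

If $x\sim x'$, there is exactly one isomorphism from $M(x')$ to $M(x)$,
by rigidity. Let $\beta(x,x')$ be the least name, in $x$, of the image of
$b$ under it. The level sets of $\beta$ are analytic. So, shrinking the
rectangle, we may assume that $\beta$ is defined and constant on a
comeager subset $H$ of the nonempty set $F_n\cap(U\times V)$. By the remark
we may also assume that every point of $V$ is $R_n$-related to a point of
$U$.

By (S2) there are $\gamma$ and a nonempty open $V'\subseteq V$ such that
$\gamma V'\subseteq V$ and, for every $x'\in V'$, we have
$\gamma\in\Gamma_n(x')$ while $b$ and $\gamma^{-1}b$ name different elements
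of $M(x')$. The homeomorphism $(x,x')\mapsto(x,\gamma x')$ from
$U\times V'$ to $U\times\gamma V'$ preserves $R_n$ in both directions,
hence also $F_n$. As $F_n\cap(U\times V')$ is nonempty, there is a pair
$(x,x')$ in it with both $(x,x')$ and $(x,\gamma x')$ in $H$. But the
element named $b$ in $\gamma x'$ corresponds to the element named
$\gamma^{-1}b$ in $x'$. Therefore $\beta(x,\gamma x')\neq\beta(x,x')$, a
contradiction.
\end{proof}

It remains to carry out the fusion.

\begin{proof}[Proof of Theorem \ref{tool}]
We are assuming that (a) fails. By Lemmas \ref{alt}, \ref{caseA} and
\ref{caseB} there is a layered system $W$. The Jankov--von Neumann theorem
gives a Baire measurable $f:W\to X$ with $A_{f(x)}\cong M(x)$. Passing to an
invariant dense $G_\delta$ set, we may assume that $f$ is continuous. Then
$x\sim x'$ iff $f(x)\,E\,f(x')$.

By Lemma \ref{two}(b), for each $n$ there are symmetric dense open subsets
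$O_{n,0}\supseteq O_{n,1}\supseteq\cdots$ of $F_n$ whose intersection is
disjoint from $\sim$. The pairs with $f(x)=f(x')$ form a closed subset of
$\sim$, so we may remove them from all the $O_{n,k}$.

Fix a complete metric on $W$. We define nonempty open sets $U_k$ and
elements $\gamma_k\in\Gamma$, starting with $U_0=W$. For $s\in2^k$ write
$$g_s=\gamma_0^{s(0)}\gamma_1^{s(1)}\cdots\gamma_{k-1}^{s(k-1)}
\qquad\mbox{and}\qquad V_s=g_sU_k.$$
Write $s\equiv_nt$ if $s$ and $t$ agree on all the columns below $n$. The
requirements at stage $k$, where $n=c(k)$, are these:
\begin{itemize}
\item[(1)] The closures of $U_{k+1}$ and $\gamma_kU_{k+1}$ lie in $U_k$, and
$V_s$ has diameter at most $2^{-k}$ for $s\in2^{k+1}$.
\item[(2)] $\gamma_k\in\Gamma_n(x)$ for every $x\in U_{k+1}$.
\item[(3)] $F_n\cap(V_{s0}\times V_{t1})\subseteq O_{n,k}$ whenever
$s,t\in2^k$ and $s\equiv_nt$.
\item[(4)] $f(V_{s0})\cap f(V_{s1})=\emptyset$ for $s\in2^k$.
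\end{itemize}
Requirements (1) and (2) at the stages before $k$ imply, for every $n$,
\begin{equation}\tag{5}
g_sx\ R_n\ g_tx\qquad\mbox{if $x\in U_k$, $s,t\in2^k$ and $s\equiv_nt$.}
\end{equation}
By transitivity it suffices to check this when $s$ and $t$ differ at a
single place $j$, where $c(j)\geq n$. The point
$x'=\gamma_{j+1}^{s(j+1)}\cdots\gamma_{k-1}^{s(k-1)}x$ lies in $U_{j+1}$, so
$(x',\gamma_jx')\in R_{c(j)}\subseteq R_n$. Applying $g_{s|_j}$ to both
coordinates gives (5).

Now suppose that $U_k$ and $\gamma_0,\dots,\gamma_{k-1}$ are defined, and
let $n=c(k)$. The set $F=F_n\cap(U_k\times U_k)$ is nonempty, since it
contains diagonal points. If $s\equiv_nt$, then by (5) the homeomorphism
$(x,x')\mapsto(g_sx,g_tx')$ from $U_k\times U_k$ to $V_s\times V_t$
preserves $R_n$ in both directions, hence also $F_n$. Consequently
$$\{(x,x')\in F:(g_sx,g_tx')\in O_{n,k}\ \mbox{for all}\ s,t\in2^k\
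\mbox{with}\ s\equiv_nt\}$$
is dense and open in $F$. So it contains a pair $(x,\gamma_kx)$ with
$\gamma_k\in\Gamma_n(x)$. Taking $s=t$, we see that
$f(g_sx)\neq f(g_s\gamma_kx)$. Any sufficiently small open neighborhood
$U_{k+1}$ of $x$ now satisfies (1)--(4). This finishes the construction.

For $u\in2^\infty$, let $x_u$ be the only point of $\bigcap_kV_{u|_k}$. The
map $u\mapsto x_u$ is continuous, and $u\mapsto f(x_u)$ is injective by
(4). We show that $u\,\EN\,v$ iff $x_u\sim x_v$.

If $u$ and $v$ agree from the place $k$ on, then $x_u=g_{u|_k}x$ and
$x_v=g_{v|_k}x$ for the same $x\in U_k$. So by (5),
\begin{equation}\tag{6}
x_u\,R_n\,x_v\qquad\mbox{if $u\equiv_nv$ and $u,v$ differ at finitely many places.}
\end{equation}

Suppose that $u\,\EN\,v$. Let $u^n$ agree with $v$ on the columns below $n$
and with $u$ on the others. By (6), $x_{u^n}\,R_n\,x_{u^{n+1}}$ for every
$n$. Since $u^0=u$ and $u^n\to v$, Lemma \ref{two}(a) gives $x_u\sim x_v$.

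Suppose instead that $u$ and $v$ differ infinitely often in some column,
and let $n$ be the first such column. By (6), a finite change in $u$ does
not alter the $\sim$-class of $x_u$, so we may assume that $u\equiv_nv$.
Then $(x_u,x_v)\in F_n$, by (6) and continuity. For each of the infinitely
many $k$ in column $n$ with $u(k)\neq v(k)$, requirement (3) and symmetry
give $(x_u,x_v)\in O_{n,k}$. Thus the pair lies in $\bigcap_kO_{n,k}$, and
$x_u\not\sim x_v$.

Hence $u\mapsto f(x_u)$ witnesses $\EN\sqsubseteq_cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The alternatives exclude each other because $\EN$ is not essentially
countable. Take $z\mapsto A_z$ from Lemma \ref{rigid}. If (b) fails, then
Theorem \ref{tool} gives a countable family $\Phi$ of functional Borel
formulas such that every $A_z$ is finitely $\Phi$-generated.

Suppose that $M=\cl_\Phi(\bar a)$. Run in a fixed order through the pairs
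consisting of a member of $\Phi$ and a tuple of positions of $\bar a$, and
list without repetitions the elements which they define. This enumerates
$M$, and so gives a copy $M^{\bar a}\in\Mod_L$. The copy is a Borel function
of $(M,\bar a)$ and depends only on the isomorphism type of this pair. The
set
$$C=\{M\in\Mod_L:M=M^{\bar a}\ \mbox{for some generating tuple}\ \bar a\}$$
is Borel and contains every $M^{\bar a}$. Two members $M,M'$ of $C$ are
isomorphic iff $M'=M^{\bar a}$ for some generating tuple $\bar a$ of $M$. So
isomorphism on $C$ is a Borel equivalence relation with countable classes.
The map $z\mapsto A_z^{\bar a}$, where $\bar a$ is the first generating
tuple of $A_z$, is a Borel reduction of $E$ to it.
\end{proof}

\section{Particular Cases.}

Every orbit equivalence relation of a Borel action of a closed subgroup of
$S_\infty$ is classifiable by countable structures \cite{BK}. So Theorem
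\ref{main} contains the Seventh Dichotomy Theorem of \cite{HK01}, with no
assumption on the group:

\begin{cor}
Let $G$ be a closed subgroup of $S_\infty$. If a Borel equivalence relation
$E$ on a Polish space is Borel reducible to the orbit equivalence relation
of a Borel action of $G$, then either $E$ is essentially countable or
$\EN\sqsubseteq_cE$. \qed
\end{cor}

Hjorth and Kechris \cite{HK96} showed that a Borel isomorphism relation is
essentially countable iff it satisfies the condition on fragments in the
next statement. We therefore have:

\begin{cor}
Let $\sigma$ be a sentence of $L_{\omega_1\omega}$ whose isomorphism
relation $\cong_\sigma$ is Borel. Then $\EN$ is not Borel reducible to
$\cong_\sigma$ iff there is a countable fragment containing $\sigma$ such
that every countable model $M$ of $\sigma$ has a tuple $\bar a$ for which
the theory of $(M,\bar a)$ in that fragment is $\aleph_0$-categorical. \qed
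\end{cor}

Borel actions of locally compact Polish groups have essentially countable
orbit equivalence relations \cite{Kec92}. Kechris, Malicki,
Panagiotopoulos and Zielinski \cite{KMPZ} proved that no other closed
subgroup of $S_\infty$ has this property. Their result can now be
sharpened.

\begin{cor}
A closed subgroup $G$ of $S_\infty$ fails to be locally compact iff $\EN$
embeds continuously into the orbit equivalence relation of the shift
action of $G$ on the injective sequences in $(2^\infty)^{\N}$.
\end{cor}

\begin{proof}
One direction follows from \cite{Kec92}. Suppose that $G$ is not locally
compact. For an injective sequence $z$, let $A_z$ have a relation for each
$G$-orbit of finite tuples, and unary predicates recording the digits of
each $z(i)$. The isomorphisms from $A_z$ to $A_{z'}$ are the $g\in G$ with
$gz=z'$. In particular $A_z$ is rigid, and it is enough to refute Theorem
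\ref{tool}(a).

If it held, some finite $F\subseteq\N$ would generate $A_z$ for a nonmeager
set of $z$. The pointwise stabilizer $G_F$ is not compact, so some $b$ has
an infinite $G_F$-orbit. There are $\varphi\in\Phi$, a tuple $\bar a$ from
$F$ and a nonempty open box $U$ such that $A_z\models\varphi(\bar a,b)$ for
comeager many $z\in U$. Let $J\supseteq F\cup\{b\}$ be a finite set
supporting $U$, and let $J_0$ consist of its points with finite
$G_F$-orbit. The group $G_{J_0}$ has finite index in $G_F$, so the points of
$J\setminus J_0$ have infinite $G_{J_0}$-orbits. By Neumann's lemma, some
$g\in G_{J_0}$ moves $J\setminus J_0$ off $J$. Then $U\cap gU\neq\emptyset$,
and for generic $z$ in this set both $b$ and $gb$ belong to
$\varphi(\bar a,A_z)$. This is impossible, as $\varphi$ is functional.
\end{proof}

Theorem \ref{main} needs $E$ to be Borel. Isomorphism of countable abelian
$p$-groups is not Borel, hence not essentially countable, and not even
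$E_0$ reduces to it (see \cite{FS,Gao}). For arbitrary relations the theorem
takes the following form.

\begin{cor}
Let $E$ be any equivalence relation on a Polish space which is
classifiable by countable structures. Then $\EN\sqsubseteq_cE$ iff there is
a Borel set on which $E$ is Borel but not essentially countable.
\end{cor}

\begin{proof}
The range of a continuous embedding of $\EN$ is such a set. Conversely,
give such a set a finer Polish topology and apply Theorem \ref{main}.
\end{proof}

\section{Closedness Under Small Unions.}

Since the obstruction in Theorem \ref{main} is a single relation on a
compact space, essential countability passes from suitable families of
subsets to the whole space. Recall that $\operatorname{cov}(\mathcal M)$ is
the least number of meager sets needed to cover $2^\infty$.

\begin{cor}
Let $E$ be a Borel equivalence relation on a Polish space $X$,
classifiable by countable structures. Each of the following implies that
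$E$ is essentially countable:
\begin{itemize}
\item[(a)] $E$ is essentially countable on every compact subset of $X$.
\item[(b)] $X$ is the union of fewer than $\operatorname{cov}(\mathcal M)$
Borel sets on each of which $E$ is essentially countable.
\end{itemize}
\end{cor}

\begin{proof}
If $E$ is not essentially countable, there is a continuous embedding
$h:2^\infty\to X$ of $\EN$ into $E$. Its range is a compact set violating
(a). Given a cover as in (b), one of its members would have a nonmeager
preimage under $h$. Then $\EN$ would be essentially countable on a
nonmeager Borel set, which it is not.
\end{proof}

\end{document}
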